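\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Bulk Burning Rate of Ignition Flames in Chaotic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a flame with ignition or Arrhenius kinetics in a smooth, incompressible, chaotic flow that is renewed at unit time intervals, in any dimension. We prove that, for every reaction rate, the bulk burning rate stays bounded below as the molecular diffusivity tends to zero. We also prove Damk\"ohler's formula with its exact constant. As the diffusivity $\kappa$ and the reaction rate $\mu$ tend to zero, with no relation between them, the bulk burning rate is asymptotic to $c_0\sqrt{D\mu}$. Here $D$ is the turbulent diffusivity and $c_0$ is the normalized laminar speed. This includes the regime in which reaction is much faster than molecular mixing, where homogenization does not apply. These fronts are not governed by a linear problem. The proof compares them with a laminar wave in a delayed Lagrangian coordinate.
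\end{abstract}

\section{Introduction}

A flame in a stirred gas consumes fuel faster than a flame in a gas at rest, and it is usually very thin compared with the eddies that stir it. A working hypothesis of turbulent combustion, going back to Damk\"ohler \cite{Dam,Pe}, is that the rate of consumption then forgets the molecular diffusivity. For slow chemistry he proposed to keep the formula for the laminar speed and to put the turbulent diffusivity in place of the molecular one. For fast chemistry he proposed a speed proportional to the intensity of the flow. Other theories differ. In Yakhot's \cite{Y}, for instance, the speed tends to zero, logarithmically, with the laminar speed.

Constantin, Kiselev, Oberman and Ryzhik \cite{CKOR} introduced the bulk burning rate in order to find out which properties of a flow govern the enhancement. Their bounds exploit streamlines that persist while a laminar flame crosses them. A chaotic flow has no such streamlines, and for it they obtain only a bound of the order of the laminar speed. The question we address is how fast a thin flame, with realistic kinetics, burns in such a flow. The main result of this paper is that both of Damk\"ohler's predictions hold for a broad class of smooth random flows, the first one with its exact constant.

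We use the model of \cite{CKOR},
\begin{equation}\label{main}
T_t+u\cdot\nabla T=\kappa\Delta T+\mu f(T),
\end{equation}
in the channel $\Omega=\R\times\T^{d-1}$, where $\T=\R/\mathbb Z$ and $d\ge2$. Points are written $z=(x,y)$ with $x\in\R$. Lengths and times are measured in the scales of the flow, so $\kappa\le1$ is the inverse P\'eclet number and $\mu$ is the Damk\"ohler number. We assume that for some $\theta\in[0,1)$
\begin{equation}\label{f}
f\in C^1([0,1]),\qquad f=0\ \text{on }[0,\theta]\cup\{1\},\qquad f>0\ \text{on }(\theta,1),\qquad f'(1)<0 .
\end{equation}
Our main interest is in ignition kinetics, $\theta>0$. The case $\theta=0$ includes the Arrhenius law $(1-T)e^{-A/T}$. Let $c_0$ be the traveling wave speed for $T_t=T_{xx}+f(T)$, the minimal one if $\theta=0$. The laminar flame speed is $v_0=c_0\sqrt{\kappa\mu}$.

Most rigorous work on enhancement concerns steady flows \cite{CKOR,KR,NR,RZ,Z}. The closest result is that of Zlato\v s \cite{Z}. For steady periodic planar flows and every combustion nonlinearity, he showed that the speed is comparable to the square root of the effective diffusivity. His constants depend on the ratio of the period to the flame width. They must do so, since in a shear flow the effective diffusivity diverges as $\kappa\to0$ while the speed stays bounded. Damk\"ohler's formula itself is known to emerge for weak reaction at fixed diffusivity, by homogenization; see \cite[Appendix]{CKOR} and \cite{RZ}. That argument needs the gas to be mixed before it reacts. A Lipschitz flow needs a time at least of order $\log(1/\kappa)$ to mix, and chaotic flows attain this rate \cite{BBPS,BCZG,CIS}. Homogenization is therefore confined to $\mu\log(1/\kappa)\ll1$. For KPP kinetics, speeds in random flows can be computed from the linearization at $T=0$ \cite{Fr,NX}. For ignition or Arrhenius kinetics that linearization contains no reaction at all, and we know of no earlier lower bound, uniform in $\kappa$, in a smooth chaotic flow.

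We now describe the flows. The first hypothesis says that they are smooth, homogeneous and renewed.
\begin{itemize}
\item[(H1)] The random field $u$ on $\T^d\times\R$ is divergence-free, has zero spatial mean, and is piecewise continuous in time. Its $C^2$ norm in space is bounded by a constant. Its restrictions to the time intervals $[n,n+1)$ are independent and identically distributed, and their law is invariant under translations of $\T^d$.
\end{itemize}
Let $\varphi_1,\varphi_2,\dots$ be the inverses of the flow maps of $u$ over the intervals $[-1,0]$, $[-2,-1],\dots$, regarded as maps of $\R^d$. By (H1), the derivative $J_n$ of $\varphi_n\circ\dots\circ\varphi_1$ at a point is a product of $n$ independent identically distributed matrices. Also, the separation of two points under these maps is a Markov chain on $\T^d$. The other two hypotheses say that the flow is chaotic.
\begin{itemize}
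\item[(H2)] The two largest Lyapunov exponents of $J_n$ satisfy $\gamma>\gamma_2$, and $n^{-1}\EE\log|J_n\nu|\to\gamma$ uniformly over unit vectors $\nu$.
\item[(H3)] Lebesgue measure is the only stationary probability measure of the separation chain on $\T^d\setminus\{0\}$.
\end{itemize}
Incompressibility and (H2) give $\gamma>0$. By theorems of Furstenberg and of Guivarc'h and Raugi, (H2) holds whenever the support of $J_1$ generates a strongly irreducible and proximal semigroup \cite[Part A, Chapter III]{BL}. In Section \ref{examples} we verify all three hypotheses for Pierrehumbert's flow and its analogues in every dimension. The turbulent diffusivity is
\[
D=\tfrac12\,\EE\big(e_1\cdot\varphi_1(0)\big)^2 .
\]
It is positive, since otherwise the $x$-component of the separation would be conserved, contrary to (H3).

The initial data satisfy $0\le T_0\le1$, with $T_0=1$ for $x<-L$ and $T_0=0$ for $x>L$. Following \cite{CKOR}, the bulk burning rate and its time averages are
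\[
V(t)=\int_\Omega T_t\,dz=\mu\int_\Omega f(T)\,dz,\qquad
\langle V\rangle_t=\frac1t\int_0^tV(s)\,ds .
\]
We write $V_-$ and $V_+$ for the lower and upper limits of $\langle V\rangle_t$ as $t\to\infty$.

\begin{thm}\label{thm1}
Assume (\ref{f}) and (H1)--(H3). For every $\delta>0$ there is $\eta>0$, depending only on $\delta$, $f$ and the law of $u$, such that for all $0<\kappa\le\eta$ and all $0<\mu\le\eta$, almost surely,
\[
(c_0-\delta)\sqrt{D\mu}\le V_-\le V_+\le(c_0+\delta)\sqrt{D\mu}.
\]
\end{thm}

Thus the burning rate is asymptotic to $v_0\sqrt{D/\kappa}$, which is Damk\"ohler's formula. Since $\kappa$ may tend to zero at fixed $\mu$, we also obtain the order of the burning rate for every reaction rate.

\begin{thm}\label{thm2}
Under the same assumptions there are $C,\kappa_0>0$ such that for all $0<\kappa\le\kappa_0$ and all $\mu>0$, almost surely,
\[
C^{-1}\min(1,\sqrt\mu)\le V_-\le V_+\le C\big(\min(1,\sqrt\mu)+v_0\big).
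\]
\end{thm}

In particular, for $\mu\ge1$ the burning rate is at least a fixed fraction of the flow velocity, however small the laminar speed is.

One might have expected otherwise. Fresh gas cannot ignite until it meets hot gas at the molecular scale, and this takes a time of order $\log(1/\kappa)$. Using this time as the reaction time gives a speed of order $(\log(1/\kappa))^{-1/2}$, which has the form of Yakhot's law. The reason this guess fails is the idea of our proof. The temperature at a point is determined by particles diffusing backward in time. Molecular noise received now changes the macroscopic path of a particle only after a delay of about $\gamma^{-1}\log\kappa^{-1/2}$. But noise is received at all times, so each step of noise selects the displacement in one later window of time. Measured by the delayed position, the particle performs a random walk with diffusivity $D$. The delay shifts the flame without slowing it.

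The difficulty is that the delay is random and the correspondence between steps and windows sometimes fails. A front with no reaction at its leading edge could be held back by a rare set of such failures. In Section \ref{step} we prove an inequality, valid in every flow, that bounds their total effect by an exponential moment. Sections \ref{stretch}--\ref{delay} estimate this moment, and Section \ref{proof} concludes.

Several tools are borrowed. The use of backward diffusions goes back to Freidlin \cite{Fr}, and writing the temperature as a laminar profile of a new unknown is the device of flamelet theory \cite{Pe}. Section \ref{stretch} is a finite-time form of Pesin's estimates \cite{BP}. The Lyapunov function in Section \ref{two} is that of Baxendale and Stroock \cite{BS}, and two particles are used to control averages in a fixed flow as in \cite{DKK,BBPS,BCZG}.

Our flows have one length scale and no memory beyond a unit time. We do not treat Navier--Stokes flows or the multiscale flows for which Yakhot's law was proposed. Nor do we show that the burning rate has a limit as $\kappa\to0$ at fixed $\mu$.

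Constants denoted by $C$ or $c'$ may change from line to line. They depend only on $f$, on the law of $u$, and on the wave under consideration. Further dependence is shown by subscripts.

\section{Preliminaries and an upper bound}\label{prelim}

Fix an integer $t>0$ and a point $z$. Put $v(\cdot,s)=-u(\cdot,t-s)$ and let
\[
dX_s=v(X_s,s)\,ds+\sqrt{2\kappa}\,dW_s,\qquad X_0=z,
\]
for all $s\ge0$, including $s>t$. The law of $v$ does not depend on $t$. We write $x_s\in\R$ for the first coordinate of $X_s$. The symbols $E,P$ refer to the Brownian motion $W$ in a fixed flow, and $\EE,\PP$ refer to both the flow and $W$. If $S$ is a bounded solution of (\ref{main}) with a Lipschitz function $g$ in place of $f$, then in each fixed flow
\begin{equation}\label{mart}
S(X_s,t-s)+\mu\int_0^sg\big(S(X_r,t-r)\big)\,dr\quad\text{is a martingale for }0\le s\le t .
\end{equation}

By (H1), the increments of the path over the intervals $[j,j+1]$ are independent and identically distributed under $\PP$. The mean of $x_{j+1}-x_j$ does not depend on the starting point, and its average over the torus vanishes because $u$ preserves volume and has mean zero. So this mean is zero. The increments are bounded up to a Gaussian term, and the maximal Hoeffding inequality gives, for intervals $I$ with integer endpoints,
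\begin{equation}\label{gauss}
\PP\big(\osc_Ix>a|I|^{1/2}\big)\le Ce^{-c'a^2}.
\end{equation}
Oscillations over non-overlapping such intervals are independent.

\begin{lemma}\label{tails}
There is $C_*$ such that for every $\delta>0$, almost surely, as $t\to\infty$ through the integers,
\[
\int_{x>C_*\sqrt\mu\,t}T\,dz\to0,\qquad\int_{x<-\delta t}(1-T)\,dz\to0 .
\]
Moreover, $V_+\le\min\big(C_*\sqrt\mu,\ \|u\|_\infty+Cv_0\big)$.
\end{lemma}
{\bf Proof.} Since $0\le f(T)\le CT$, (\ref{mart}) gives $T\le e^{C\mu t}P(x_t\le L)$ and $1-T\le P(x_t\ge-L)$. By (\ref{gauss}) both integrals have exponentially small expectations, and the Borel--Cantelli lemma applies. The function $t\langle V\rangle_t=\int(T-T_0)\,dz$ is nondecreasing, so $V_+\le C_*\sqrt\mu$. The other bound follows, as in \cite{CKOR}, by comparison with the supersolution $\exp\big(-\sqrt{\mu/\kappa}\,(x-L-(\|u\|_\infty+Cv_0)t)\big)$. $\Box$

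\medskip
We shall compare $T$ with solutions for nearby nonlinearities. Let $Q\in C^2([\alpha,\alpha'])$ be positive inside the interval and zero at its ends, and let $c\in\R$. Define $g=Q(c-Q')$, and let $U:\R\to(\alpha,\alpha')$ solve $U'=-Q(U)$. We call $(U,g,c)$ a \emph{wave}. It satisfies
\begin{equation}\label{wave}
U''+cU'+g(U)=0,\qquad U'<0,\qquad|g(U)|+|U''|+|U'''|\le C|U'| .
\end{equation}
We extend $f$ by zero outside $[0,1]$.

\begin{lemma}\label{waves}
For every small $\delta>0$ there are waves $(U_\pm,g_\pm,c_0\pm\delta)$ with $g_-\le f$ and $g_+\ge f$, whose ranges satisfy $\alpha_-<0$, $1-\delta<\alpha'_-<1$, $\alpha_+=0$ and $\alpha'_+>1$.
\end{lemma}
{\bf Proof.} We use two classical facts \cite{AW,HR,BN}. First, there is $Q\in C^1([0,1])$, positive in $(0,1)$ and zero at the ends, with $Q'+f/Q=c_0$. Second, if $\theta=0$, then cutting $f$ off near $0$ gives ignition nonlinearities below $f$ whose speeds tend to $c_0$. We need functions $Q_\pm$ with $Q_-'+f/Q_-\ge c_0-\delta$ and $Q_+'+f/Q_+\le c_0+\delta$.

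For $Q_-$ we may assume $\theta>0$, by the second fact. Then $Q(T)=c_0T$ on $[0,\theta]$, and we extend $Q$ to $T<0$ by this formula. For small $\eta>0$ let $Q_-=Q+\eta(\theta-T)$, restricted to the interval around $0$ on which it is positive. It is $C^2$ there, and the interval is as required. Where $f>0$ we have $Q_-<Q$, so $Q_-'+f/Q_-\ge c_0-\eta$.

The function $Q+\delta T/2$ satisfies the inequality for $Q_+$ with $\delta/2$ in place of $\delta$, and it is at least $\delta T/2$. Let $Q_+$ be a smooth function, close to it in $C^1$, with $Q_+(0)=0$. Continue $Q_+$ smoothly beyond $T=1$, with slope at most $c_0+\delta$, until it vanishes. $\Box$

\section{Comparison with a laminar wave over one time step}\label{step}

In this section the flow is fixed and arbitrary. Let $(U,g,c)$ be a wave, and let $S$ solve (\ref{main}) with $g$ in place of $f$ and with values in the range of $U$. Divide time into \emph{steps} of length $\tau$, and put
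\[
\sigma=\mu\tau,\qquad b=\sigma^{-1/2},\qquad\zeta_k=U^{-1}\big(S(X_{k\tau},t-k\tau)\big).
\]
Let $E_k$ denote conditional expectation given $W$ up to time $k\tau$.

The next lemma tests the solution against an arbitrary random variable $\psi$ with mean near $0$ and variance near $2$. We stress that $\psi$ may depend on the distant future of the path.

\begin{lemma}\label{onestep}
There is $C$ such that if $K\ge1$ and $K\sqrt\sigma\le1/C$, then for every random variable $\psi$ with $|\psi|\le K$, every $k$ with $(k+1)\tau\le t$, and both choices of sign,
\[
\pm b(\zeta_k+c\sigma)\le\log E_k\,e^{\pm(b\zeta_{k+1}-\psi)}+C\big(|E_k\psi|+|E_k\psi^2-2|+K^3\sigma\big).
\]
\end{lemma}
{\bf Proof.} Replacing $U(\xi)$, $g(T)$, $c$ by $-U(-\xi)$, $-g(-T)$, $-c$ exchanges the signs, so we treat the upper one. We take $k=0$ and may assume that the right side is finite. Put $\eta=\psi/b$ and $\delta=K/b$, so that $|\eta|\le\delta$ and $\sigma\le\delta^2$. Define the number $\xi$ by $e^{b\xi}=Ee^{b(\zeta_1-\eta)}$, and set
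\[
w=\zeta_1-\eta-\xi,\qquad\omega=\frac{e^{bw}-1}{b},\qquad p=|U'(\xi)|,\qquad\bar Y=U(\xi).
\]
Then $E\omega=0$ and $\omega\ge-1/b$, so $E|\omega|\le2/b$.

Let $A=\sup|U''/U'|$. Then $|U'(\xi+\eta+w)|$ lies between $pe^{-A(\delta+|w|)}$ and $pe^{A(\delta+|w|)}$. Consider $U(\xi+\eta+w)+p(e^{bw}-1)/b$ as a function of $w$. If $b\ge2A$, its derivative is positive for $w>2A\delta/b$, negative for $w<-2A\delta/b$, and $O(p\delta)$ in between. So the function never falls more than $Cp\delta^2/b$ below its value at $w=0$, and
\begin{equation}\label{Z}
U(\zeta_1)\ge Z:=U(\xi+\eta)-p\omega-Cp\delta^3 .
\end{equation}

Next we include the reaction. Let $Y_s=S(X_s,t-s)$, and write $g(Y_s)=g(\bar Y)+a_s(Y_s-\bar Y)$ with $a_s$ bounded and adapted. Put $m_s=\exp(\mu\int_0^sa_r\,dr)$, which is $1+O(\sigma)$ for $s\le\tau$. By (\ref{mart}),
\[
Y_0-\bar Y=E\Big[m_\tau(Y_\tau-\bar Y)+\mu g(\bar Y)\int_0^\tau m_s\,ds\Big].
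\]
Since $m_\tau>0$ and $Y_\tau=U(\zeta_1)$, we may use (\ref{Z}). We have $E|Z-\bar Y|\le Cp\delta$ and $|g(\bar Y)|\le Cp$. Taylor's formula and (\ref{wave}) now give
\[
Y_0-\bar Y\ge U'(\xi)E\eta+\tfrac12U''(\xi)E\eta^2+\sigma g(\bar Y)-Cp\delta^3\ge p\,(c\sigma-C\epsilon),
\]
where $\epsilon=|E\eta|+|E\eta^2-2\sigma|+\delta^3$. As $\sigma^2\le\epsilon\le C\delta$ and $\delta$ is small, the right side is at least $U(\xi-c\sigma+C'\epsilon)-\bar Y$ for a larger constant $C'$. Since $U$ is decreasing, $\zeta_0\le\xi-c\sigma+C'\epsilon$. Multiplying by $b$ proves the lemma. $\Box$

\section{Stretching along a particle path}\label{stretch}

Let $J_{r,s}$ solve $\partial_sJ_{r,s}=\nabla v(X_s,s)J_{r,s}$ with $J_{r,r}=I$, and put
\[
\ell_s=\log|J_{0,s}e_1|,\qquad\nu_s=e^{-\ell_s}J_{0,s}e_1 .
\]
The function $\ell$ is Lipschitz. We fix a small $\eps>0$, take $\tau$ to be a large integer, and set $R=\tau^{1/3}$. Constants without the subscript $\eps$ do not depend on $\eps$.

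An interval $I=[i,j]$ with integer endpoints and $|I|\ge R$ is called \emph{bad} if one of the following holds:
\[
\big|\ell_j-\ell_i-\gamma|I|\big|>\eps|I|,\qquad\log\|{\wedge^2}J_{i,j}\|>(\gamma+\gamma_2+\eps)|I|,\qquad\osc_IW>|I| .
\]
For $0\le\kappa\le\kappa_\eps$ we have
\begin{equation}\label{LD}
\PP\big(I\text{ is bad}\ \big|\ v\text{ and }W\text{ up to time }i\big)\le C_\eps e^{-c'_\eps|I|}.
\end{equation}
Indeed, by (H2) we can choose $m$ such that, for $\kappa=0$,
\[
\big|\EE\log|J_{0,m}\nu|-\gamma m\big|\le\eps m/3\quad\text{for all unit }\nu,\qquad\EE\log\|{\wedge^2}J_{0,m}\|\le(\gamma+\gamma_2+\eps/3)m .
\]
By continuity the same holds with $\eps/2$ for small $\kappa$. Cutting $I$ into pieces of length $m$ and applying Azuma's inequality gives (\ref{LD}). The argument applies to any initial direction in place of $\nu_i$.

An integer time $s$ is called \emph{regular} if no bad interval $I$ lies within distance $|I|/\eps$ of $s$. Irregular times are rare in the following strong sense.

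\begin{lemma}\label{few}
Let $t=n\tau$, and let $N$ be the number of steps in $[0,t]$ that contain an irregular time. For every $\beta$ and $\eps$ we have $\EE e^{\beta N}\le e^{\eps n}$, provided $\tau$ is large enough and $\kappa\le\kappa_\eps$.
\end{lemma}
{\bf Proof.} Almost surely, only finitely many bad intervals $I$ lie within distance $|I|/\eps$ of $[0,t]$. Go through them in order of decreasing length, and select each one that overlaps none already selected. Every irregular time in $[0,t]$ is within distance $2|I|/\eps$ of a selected $I$. Hence $N\le\sum(5|I|/(\eps\tau)+3)$, summed over the selected intervals. By successive conditioning in (\ref{LD}), a given non-overlapping family consists of bad intervals with probability at most $\prod C_\eps e^{-c'_\eps|I|}$. Summing over families, we get for large $\tau$
\[
\EE e^{\beta N}\le\exp\Big(\sum_IC_\eps e^{3\beta}e^{-c'_\eps|I|/2}\Big).
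\]
There are at most $t+1+l/\eps$ intervals of length $l\ge R$ in this sum. So the sum is at most $C_{\eps,\beta}\,n\tau e^{-c'_\eps R/3}\le\eps n$. $\Box$

\medskip
If $s$ is regular, then for all $0\le r\le r'$ and all integers $i\ge0$,
\begin{align}
|\ell_r-\ell_s-\gamma(r-s)|&\le\eps|r-s|+CR,\label{R1}\\
\osc_{[i,i+1]}W&\le R+1+\eps|i-s|,\label{R2}\\
\|J_{r,r'}\|&\le\exp\big(\ell_{r'}-\ell_r+C(R+\eps|r-s|)\big).\label{R3}
\end{align}
The first two follow directly from the definition. For the third, put
\[
q(r')=\|{\wedge^2}J_{r,r'}\|\,e^{-2(\ell_{r'}-\ell_r)},\qquad l=R+\eps|r-s|+3 .
\]
For $r'-r\le l$ we have $q(r')\le e^{Cl}$. For $r'-r>l$ the interval $[\lfloor r\rfloor,\lfloor r'\rfloor]$ is not bad, so $q(r')\le Ce^{-(\gamma-\gamma_2-3\eps)(r'-r)}$. Thus $\sup q+\int_r^\infty q\le e^{Cl}$. For a unit vector $\nu$, write
\[
e^{-(\ell_{r'}-\ell_r)}J_{r,r'}\nu=a(r')\nu_{r'}+\nu^\perp(r'),\qquad\nu^\perp(r')\perp\nu_{r'} .
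\]
Taking the exterior product with $\nu_{r'}$ gives $|\nu^\perp|\le q$. Differentiating in $r'$ gives $|a'|\le C|\nu^\perp|$. This proves (\ref{R3}).

Between two regular times, the linearized flow describes nearby particles until their distance is almost macroscopic, however long that takes. Say that a continuous path $W'$ is \emph{moderate after $s$} if $\osc_{[i,i+1]}W'\le R+i-s$ for all integers $i\ge s$. A Brownian path fails to be moderate with probability at most $Ce^{-c'R^2}$.

\begin{lemma}\label{tube}
There are $C_0,C_1$ such that the following holds for small $\eps$ and large $\tau$. Let $s<j$ be regular times, put $h_r=\sqrt\kappa\,e^{\ell_r-\ell_s}$, and suppose $h_j\le e^{-C_1R}$. Let $X'$ start from $X_s$ at time $s$ and be driven by a path $W'$ that is moderate after $s$. Then
\begin{align}
|X'_r-X_r|&\le e^{C_0R}h_r\le\tfrac1{10}\qquad\text{for }s\le r\le j,\label{tube1}\\
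\Big|X'_j-X_j-\sqrt{2\kappa}\int_s^jJ_{r,j}\,d(W'-W)_r\Big|&\le e^{-R}h_j .\label{tube2}
\end{align}
\end{lemma}
{\bf Proof.} By Duhamel's formula and the $C^2$ bound on $v$,
\[
X'_r-X_r=\sqrt{2\kappa}\int_s^rJ_{q,r}\,d(W'-W)_q+\int_s^rJ_{q,r}\,O(|X'_q-X_q|^2)\,dq .
\]
The first integral is defined by parts, since $J_{q,r}$ is Lipschitz in $q$. We integrate by parts on each unit interval and use (\ref{R1})--(\ref{R3}) at the regular time $s$. For small $\eps$, the first term is at most
\[
Ch_r\sum_{i\ge s}e^{-(\ell_i-\ell_s)+C(R+\eps(i-s))}(R+1+i-s)\le\tfrac12e^{C_0R}h_r
\]
for a suitable $C_0$. Suppose that the first inequality in (\ref{tube1}) holds up to time $r$. We now use (\ref{R1}) and (\ref{R3}) at the regular time $j$. They give $h_q\le h_je^{CR-(\gamma-\eps)(j-q)}$, and they bound the second term by
\[
Ce^{2C_0R}h_r\int_s^jh_q\,e^{C(R+\eps(j-q))}\,dq\le e^{C'R}h_rh_j .
\]
If $C_1\ge C'+1$, this is at most $e^{-R}h_r$. By continuity, the first inequality in (\ref{tube1}) holds up to time $j$, and (\ref{tube2}) follows. The second inequality in (\ref{tube1}) holds for large $C_1$ because $h_r\le e^{CR}h_j$. $\Box$

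\section{Two particles in the same flow}\label{two}

Once two particles have separated, their displacements become independent. We need this uniformly in $\kappa$. Consider two particles in the flow $v$, driven by independent Brownian motions $W'$ and $W''$. Their separation $\rho_j\in\T^d$ at integer times is a Markov chain under $\PP$. We write $|\rho|$ for the distance to $0$ on the torus.

\begin{lemma}\label{clt}
Let $\tau'\to\infty$ and $\kappa\to0$, and suppose that $\log(|\rho_0|+\sqrt\kappa)=o(\tau')$. Then the $x$-displacements of the two particles over the time $\tau'$, divided by $\sqrt{D\tau'}$, converge in law under $\PP$ to independent centered Gaussian variables of variance $2$.
\end{lemma}
{\bf Proof.} Put $\Psi(\rho)=(|\rho|+\sqrt\kappa)^{-p}$. We first show that for suitable $p\in(0,\frac12]$ and $m$, both independent of $\kappa$,
\begin{equation}\label{drift}
\EE\Psi(\rho_m)\le\tfrac12\Psi(\rho_0)+C .
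\end{equation}
Let $a=|\rho_0|+\sqrt\kappa$. Gronwall's inequality, run backward in time, gives for $j\le m$
\begin{equation}\label{gron}
a\le C_m(|\rho_j|+\sqrt\kappa)\big(1+\osc_{[0,m]}W'+\osc_{[0,m]}W''\big).
\end{equation}
This proves (\ref{drift}) when $a$ is bounded below. It also shows that $\Psi(\rho_m)/\Psi(\rho_0)$ is uniformly integrable. So consider a sequence with $a\to0$, $\rho_0/a\to\bar\rho$ and $\sqrt\kappa/a\to1-|\bar\rho|$. Then $\rho_m/a$ converges in law to
\[
Z=J_{0,m}\bar\rho+\sqrt2\,(1-|\bar\rho|)\int_0^mJ_{r,m}\,d(W'-W'')_r ,
\]
with $J$ computed along a path without noise. Given the flow, $Z$ is Gaussian and $E|Z|^2\ge c'|J_{0,m}\nu|^2$. Here $\nu$ is the direction of $\bar\rho$, arbitrary if $\bar\rho=0$, and $c'$ does not depend on $m$. Every Gaussian vector in $\R^d$ satisfies $E|Z|^{-p}\le C(E|Z|^2)^{-p/2}$ for $p\le\frac12$. By (\ref{LD}) with one fixed small value of $\eps$,
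\[
\EE|Z|^{-p}\le C\,\EE|J_{0,m}\nu|^{-p}\le Ce^{-p\gamma m/2}+Ce^{(Cp-c')m}.
\]
This is at most $\frac14$ if $p$ is small and $m$ is large. Hence (\ref{drift}) holds for small $a$ as well.

By (\ref{drift}) and (\ref{gron}), $\EE\Psi(\rho_j)\le C2^{-j/m}\Psi(\rho_0)+C$. So, outside an initial period of length $o(\tau')$, we have $\PP(|\rho_j|<\delta)\le C(\delta+\sqrt\kappa)^p$ for every $\delta>0$. Let $\pi$ be the empirical measure of $\rho_0,\dots,\rho_{\tau'-1}$, and let $\Pi_\kappa$ be the transition operator of the chain. For continuous $\phi$, the integral $\int(\phi-\Pi_\kappa\phi)\,d\pi$ is an average of bounded martingale differences plus $O(1/\tau')$, so it tends to zero in probability. Moreover, $\Pi_\kappa\phi$ converges uniformly to the continuous function $\Pi_0\phi$. Therefore every limit in law of $\pi$ is almost surely stationary for $\Pi_0$ and gives no mass to $0$. By (H3), $\pi$ converges in probability to Lebesgue measure.

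The unit-time $x$-increments of the two particles are martingale differences with uniformly Gaussian tails. Their conditional variances are $2D+o(1)$. Their conditional covariance is $B(\rho_j)+o(1)$, where
\[
B(\rho)=\EE[\chi(0)\chi(\rho)],\qquad\chi(z)=e_1\cdot(\varphi_1(z)-z).
\]
The function $B$ is continuous, and $\int B=0$ because $\int\chi\,dz=0$ in every flow. So the time average of the conditional covariance tends to zero in probability. The martingale central limit theorem \cite[Corollary 3.1]{HH}, applied to linear combinations of the two displacements, completes the proof. $\Box$

\section{Delayed displacements}\label{delay}

We now construct the variables $\psi$ to be used in Lemma \ref{onestep}. The variable attached to step $k$ should be nearly Gaussian given the noise before that step, and nearly determined by the noise up to its end. These variables should also add up to the displacement of the particle.

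\begin{prop}\label{digits}
For every $\beta\ge1$ there is $K_0$ such that for each $K\ge K_0$ the following holds, provided the integer $\tau$ is large enough and $\kappa$ is small enough. The two thresholds depend on $\beta$ and $K$, but not on each other. There are random variables $\psi_k$ with $|\psi_k|\le K$ for which the quantities
\[
e_k=|E_k\psi_k|+|E_k\psi_k^2-2|,\qquad d_k=\max_\pm\big|\log E_{k+1}e^{\pm\psi_k}\mp\psi_k\big|,
\]
\[
\mathcal E=\Big|\frac{x_t-x_0}{\sqrt{D\tau}}-\sum_{k<n}\psi_k\Big|+\sum_{k<n}(e_k+d_k),\qquad t=n\tau,
\]
satisfy $\EE e^{\beta\mathcal E}\le C_{\kappa,K,\beta}\exp(nK^{-7})$ for all $n$ and $z$.
\end{prop}
{\bf Proof.} We shall choose $\eps$ after $K$, and then $\tau$ and $\kappa$. There are four parts. We define $\psi_k$ and locate the delay, we show that most steps are good, we find the conditional law of $\psi_k$, and we add up the errors.

\medskip
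{\it The delay.} Given the flow and the noise up to time $k\tau$, let $X'$ and $X''$ be two independent continuations of the path. Let $s_k$ be the first integer $j\ge k\tau$ at which the event
\begin{equation}\label{close}
\operatorname{dist}_{\T^d}(X'_j,X''_j)+\sqrt\kappa<e^{-(C_1+2)R}
\end{equation}
has conditional probability at most $1/R$. The time $s_k$ depends only on the flow and on $X_{k\tau}$, and the event $\{s_k=j\}$ involves the flow only up to time $j$. Put $\tau'=\lfloor(1-2C_3\eps)\tau\rfloor$, with $C_3$ fixed below, and
\[
\Delta_k=\frac{x_{s_k+\tau'}-x_{s_k}}{\sqrt{D\tau}} .
\]
We call $[s_k,s_k+\tau']$ the \emph{window} of step $k$. Let $\psi_k$ be $\Delta_k$ truncated at $\pm K$, and let $\psi_k=0$ if $s_k=\infty$.

To locate $s_k$ we use the stretching along the path $X$ itself. Let $j_k$ be the first integer $j\ge k\tau$ with $\sqrt\kappa\,e^{\ell_j-\ell_{k\tau}}\ge e^{-(C_1+1)R}$. We claim that
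\begin{equation}\label{locate}
j_k-C_2R\le s_k\le j_k\qquad\text{if }k\tau\text{ and }j_k\text{ are regular}.
\end{equation}
If $j_k=k\tau$, then (\ref{close}) is impossible and $s_k=k\tau$. Otherwise Lemma \ref{tube} applies with $s=k\tau$ and $j=j_k$, and $h_j$ is comparable to $e^{-(C_1+1)R}$. We keep the reference path $X$ fixed and average over the noises $W',W''$ of the continuations. If both are moderate, then by (\ref{tube2})
\[
X'_j-X''_j=\sqrt{2\kappa}\int_s^jJ_{r,j}\,d(W'-W'')_r+O(e^{-R}h_j).
\]
The first term is a Gaussian vector. Its component along $\nu_j$ has variance
\[
4\kappa\int_s^j|J_{r,j}^T\nu_j|^2\,dr\ge4\kappa\int_s^{s+1}e^{2(\ell_j-\ell_r)}\,dr\ge c'h_j^2 .
\]
By (\ref{tube1}) the distance on the torus is the Euclidean one. So (\ref{close}) has probability at most $Ce^{-R}$ at time $j_k$, and $s_k\le j_k$. On the other hand, for $s\le r\le j_k-C_2R$, (\ref{R1}) gives $\sqrt\kappa\le e^{CR}h_r$ and $h_r\le e^{CR-\gamma C_2R/2}h_j$. If $C_2$ is large, (\ref{tube1}) shows that (\ref{close}) holds at time $r$ whenever both noises are moderate. This proves (\ref{locate}).

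\medskip
{\it Good steps.} Call $k<n$ \emph{good} if $j_{k+1}\le t$ and the four times $k\tau$, $(k+1)\tau$, $j_k$, $j_{k+1}$ are regular. The number $\ell_{j_k}-\ell_{k\tau}$ is the same for all $k$ with $j_k<\infty$, up to $O(1)$. If $k<k'$ and both $k\tau$ and $k'\tau$ are regular, then $j_k$ and $j_{k'}$ are finite by (\ref{R1}), and for large $\tau$
\begin{equation}\label{levels}
\ell_{j_{k'}}-\ell_{j_k}=\ell_{k'\tau}-\ell_{k\tau}+O(1)\ge(\gamma-2\eps)\tau .
\end{equation}
Since $\ell$ is Lipschitz, each step contains at most $C$ of the times $j_k$ with $k\tau$ regular. For these $k$, (\ref{R1}) also gives $j_k-k\tau\le C(\log(1/\kappa)+R)$. Hence the number $N'$ of indices $k<n$ that are not good satisfies
\begin{equation}\label{Nprime}
N'\le CN+C\big(1+\log(1/\kappa)\big),
\end{equation}
with $N$ as in Lemma \ref{few}.

If $j_k$ is regular as well, (\ref{levels}) and (\ref{R1}) give $j_{k'}-j_k\ge(1-C_3\eps)\tau$. This fixes $C_3$. Together with (\ref{locate}) it shows that, for large $\tau$, the windows of the good steps lie in $[0,t]$, do not overlap, and come in the order of their indices. It also shows that $s_k+\tau'\le j_{k+1}$ for good $k$.

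Let $k$ be good. By Lemma \ref{tube} with $s=(k+1)\tau$ and $j=j_{k+1}$, every moderate continuation from time $(k+1)\tau$ stays within $\frac1{10}$ of $X$ throughout the window of step $k$. (This is trivial if $j_{k+1}=(k+1)\tau$.) Such a continuation has the same $s_k$, so its value of $\psi_k$ differs from that of $X$ by at most $(D\tau)^{-1/2}$. Therefore, for large $\tau$,
\begin{equation}\label{dk}
d_k\le\eps\qquad\text{for good }k .
\end{equation}

\medskip
{\it The conditional law.} Let $\mathcal G_j$ be generated by the flow $v$ up to time $j$ and by the whole path $W$. Then $s_k$ is a stopping time for $(\mathcal G_j)$, and $e_k$ is $\mathcal G_{s_k+\tau'}$-measurable. Let $\phi$ be bounded and continuous, with mean zero for the centered Gaussian law of variance $2(1-2C_3\eps)$. On $\{s_k<\infty\}$,
\[
\big(E_k\phi(\Delta_k)\big)^2=E_k\big[\phi(\Delta'_k)\phi(\Delta''_k)\big],
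\]
where the primes refer to the two independent continuations. We take the conditional expectation given $\mathcal G_{s_k}$. The flow after time $s_k$ is independent of $\mathcal G_{s_k}$ and has its original law. By the definition of $s_k$, the pair $(X'_{s_k},X''_{s_k})$ violates (\ref{close}) with probability at least $1-1/R$. Since $R=o(\tau')$, Lemma \ref{clt} shows that the conditional expectation tends to zero, uniformly, as $\tau\to\infty$ and $\kappa\to0$.

We apply this to the truncation at $\pm K$ and to its square, each minus its Gaussian mean. For a suitable $C$, the events
\[
B_k=\big\{s_k<\infty,\ e_k>C(\eps+e^{-K^2/5})\big\}
\]
then satisfy $\PP(B_k\,|\,\mathcal G_{s_k})\le p$, where $p\to0$ as $\tau\to\infty$ and $\kappa\to0$.

Let $N''$ be the number of good $k$ for which $B_k$ occurs. If $k_1<\dots<k_m$ are all good, then $s_{k_{i+1}}\ge s_{k_i}+\tau'$ for each $i$. Condition successively on $\mathcal G_{s_{k_m}},\dots,\mathcal G_{s_{k_1}}$. The probability that these inequalities hold and that all the $B_{k_i}$ occur is at most $p^m$. Summing over sets of indices gives, for every $\beta'>0$,
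\begin{equation}\label{Nsecond}
\EE e^{\beta'N''}\le(1+e^{\beta'}p)^n .
\end{equation}

\medskip
{\it The sum of the errors.} For every $k$ we have $|\psi_k|+e_k+d_k\le CK^2$. It remains to compare $(x_t-x_0)/\sqrt{D\tau}$ with the sum of $\psi_k$ over good $k$. The difference comes from the truncation and from the times not covered by good windows.

Let $O_i$ be the oscillation of $x/\sqrt{D\tau}$ over step $i$. A window meets at most two steps, and a step meets at most three good windows. So the total truncation error is at most $3\sum_{i<n}(O_i-K/2)_+$.

The uncovered part of $[0,t]$ consists of at most $n+1$ intervals, of total length at most $C(\eps n+N')\tau$. Cut $[0,t]$ into at most $2n/\eps$ fixed pieces with integer endpoints and length at most $\lfloor\eps\tau\rfloor$, all but the last having exactly this length. Let $o_i$ be the oscillation of $x/\sqrt{D\tau}$ over piece $i$. The uncovered part meets at most $C(n+N'/\eps)$ pieces, each in a single interval. Its contribution is therefore at most
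\[
C\eps^{1/4}(n+N'/\eps)+\sum_i(o_i-\eps^{1/4})_+ .
\]
Combining these bounds with (\ref{dk}) and the definition of $B_k$, we obtain
\begin{equation}\label{total}
\mathcal E\le Cn\big(\eps^{1/4}+e^{-K^2/5}\big)+\frac{CK^2}{\eps}(N'+N'')+3\sum_{i<n}\Big(O_i-\frac K2\Big)_++\sum_i(o_i-\eps^{1/4})_+ .
\end{equation}
Each of the last two sums has independent terms. By (\ref{gauss}), if $K$ is large and $\eps$ is small in terms of $\beta$,
\[
\EE e^{12\beta(O_i-K/2)_+}\le1+Ce^{-c'K^2},\qquad\EE e^{4\beta(o_i-\eps^{1/4})_+}\le1+Ce^{-c'/\sqrt\eps}.
\]
We apply H\"older's inequality to the four random terms in (\ref{total}). Choose first $K_0$, and then $\eps$, so that the first term and the last two contribute at most $nK^{-7}/2$ to $\log\EE e^{\beta\mathcal E}$, and so that $\eps\le K^{-7}/4$. By (\ref{Nprime}), Lemma \ref{few} and (\ref{Nsecond}), the terms $N'$ and $N''$ contribute at most $nK^{-7}/2+C_{\kappa,K,\beta}$ once $\tau$ is large and $\kappa$ is small. $\Box$

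\section{Bulk burning rate in chaotic flows}\label{proof}

We first show that every wave travels at the speed predicted by Damk\"ohler. Put $\lambda=\sqrt{\mu/D}$.

\begin{prop}\label{speed}
Let $(U,g,c)$ be a wave and let $\delta>0$. Let $S$ solve (\ref{main}) with $g$ in place of $f$ and with initial data $U(\lambda x+a)$. If $\kappa$ and $\mu$ are small enough, with thresholds independent of each other and of $a$, then there are an integer $\tau$ and constants $A,A'>0$ such that
\[
\PP\Big(\big|U^{-1}(S(z,t))-\lambda x-a+c\mu t\big|>\delta\mu t\Big)\le Ae^{-A't}
\]
for all $z\in\Omega$ and all multiples $t$ of $\tau$.
\end{prop}
{\bf Proof.} By the strong maximum principle, $S$ takes values in the range of $U$. Fix a large $K$ and let $\tau=\lfloor K^{-10}/\mu\rfloor$. For small $\mu$ this is large, and $K^{-10}/2\le\sigma\le K^{-10}$. Lemma \ref{onestep}, with the variables $\psi_k$ of Proposition \ref{digits}, gives
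\[
e^{\pm b(\zeta_k+c\sigma)}\le e^{C(e_k+K^3\sigma)}\,E_k\Big[e^{\pm b\zeta_{k+1}}\,E_{k+1}e^{\mp\psi_k}\Big].
\]
In a fixed flow, $e_k$ is determined by the noise up to time $k\tau$, and $E_{k+1}e^{\mp\psi_k}$ by the noise up to time $(k+1)\tau$. So we may iterate over $k<n=t/\tau$:
\[
e^{\pm b(\zeta_0+c\mu t)}\le e^{CnK^3\sigma}\,E\Big[e^{\pm b\zeta_n}\prod_{k<n}e^{Ce_k}E_{k+1}e^{\mp\psi_k}\Big].
\]
Here $\zeta_n=\lambda x_t+a$ and $b\lambda=(D\tau)^{-1/2}$. Also $E_{k+1}e^{\mp\psi_k}\le e^{\mp\psi_k+d_k}$. Hence
\[
\exp\big(\pm b(\zeta_0-\lambda x-a+c\mu t)\big)\le e^{CnK^3\sigma}\,Ee^{C\mathcal E}.
\]
We average over the flow and apply Proposition \ref{digits} with $\beta=C$. Since $nK^{-7}\le2nK^3\sigma\le2K^{-2}b\mu t$, we get
\[
\EE\exp\big(\pm b(\zeta_0-\lambda x-a+c\mu t)\big)\le C_{\kappa,K}\exp\big(CK^{-2}b\mu t\big).
\]
Choose $K$ with $CK^{-2}\le\delta/2$ and apply Chebyshev's inequality. $\Box$

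\medskip
{\it Remark.} No sign condition on $g$ or $c$ was used, so the proposition also applies to bistable waves.

\medskip
{\bf Proof of Theorem \ref{thm1}.} Take the waves of Lemma \ref{waves}, and choose $a_\pm$ so that
\[
U_-(\lambda x+a_-)\le T_0\le U_+(\lambda x+a_+).
\]
The corresponding solutions satisfy $S_-\le T\le S_+$, by the comparison principle. Note that $\mu/\lambda=\sqrt{D\mu}$. By Proposition \ref{speed}, at large times $t$ that are multiples of a fixed integer, each of the statements
\begin{align*}
T(z,t)&\ge1-\delta&&\text{if }x\le(c_0-3\delta)\sqrt{D\mu}\,t,\\
T(z,t)&\le\delta&&\text{if }x\ge(c_0+3\delta)\sqrt{D\mu}\,t
\end{align*}
fails with exponentially small probability, uniformly in $z$. By Fubini's theorem and the Borel--Cantelli lemma, almost surely for all large such $t$, they hold outside a subset of $\{|x|\le C_*\sqrt\mu\,t\}$ of measure at most $1$. Now $t\langle V\rangle_t=\int(T-\mathbf 1_{x<0})\,dz+O(1)$, and this function of $t$ is nondecreasing. With Lemma \ref{tails} we conclude that
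\[
(1-\delta)(c_0-3\delta)\sqrt{D\mu}\le V_-\le V_+\le(c_0+3\delta)\sqrt{D\mu}+\delta C_*\sqrt\mu .
\]
Since $\delta$ is arbitrary, the theorem follows. $\Box$

\medskip
{\bf Proof of Theorem \ref{thm2}.} The upper bound is in Lemma \ref{tails}. Apply Theorem \ref{thm1} with $\delta=c_0/2$, and put $\kappa_0=\eta$. This gives the lower bound for $\mu\le\eta$. Since $f\ge0$, the solution increases with $\mu$, and so does $V_-$. This gives the lower bound for $\mu>\eta$. $\Box$

\section{Examples}\label{examples}

{\it Example 1.} Let $A>0$, and let the phases $\omega_{n,i}$ be independent and uniform on $\T$. With indices taken modulo $d$, put
\[
u(z,t)=A\sin\big(2\pi(z_{i+1}-\omega_{n,i})\big)\,e_i\qquad\text{for }n+\frac{i-1}d\le t<n+\frac id,\quad i=1,\dots,d .
\]
For $d=2$ this is Pierrehumbert's flow \cite{Pi}, whose mixing properties were established in \cite{BCZG}. Hypothesis (H1) is clear, and $D=A^2/(4d^2)$.

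The matrix $J_1$ is a product of the shear matrices $I+(2\pi A/d)\cos\phi_i\,e_i\otimes e_{i+1}$, with independent uniform angles $\phi_i$. So its support contains $I+s\,e_i\otimes e_{i+1}$ for every $i$ and all small $|s|$. These matrices generate $SL_d(\R)$ as a semigroup, and (H2) follows.

The $i$-th shear changes the separation by
\[
\rho_i\mapsto\rho_i+\frac{2A}d\sin(\pi\rho_{i+1})\cos\phi ,
\]
with a fresh uniform angle $\phi$. Starting from $\rho\ne0$, all coordinates are almost surely nonzero after $d$ units of time. After one more unit, the law of the separation has a density. So any stationary probability measure on $\T^d\setminus\{0\}$ has a density $h$. Since Lebesgue measure is stationary, so is the density $\min(h,M)$ for each $M$. Expanding in Fourier series in $\rho_i$ shows that the $i$-th shear strictly decreases the $L^2$ norm of a density unless it is independent of $\rho_i$, and in that case it leaves the density unchanged. Hence $\min(h,M)$ is constant, and (H3) holds.

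Theorem \ref{thm1} now gives, for every amplitude $A$ and every $f$ satisfying (\ref{f}),
\[
V_\pm=\frac{c_0A}{2d}\sqrt\mu\,\big(1+o(1)\big)\qquad\text{as }(\kappa,\mu)\to(0,0).
\]

\medskip
{\it Example 2.} Fix the gas, say $\kappa=\mu=1$, and stir it with the flow $Au(z,At)$, where $u$ satisfies (H1)--(H3). Rescaling time gives (\ref{main}) with $\kappa=\mu=1/A$. By Theorem \ref{thm1},
\[
V_\pm=c_0\sqrt{DA}\,\big(1+o(1)\big)\qquad\text{as }A\to\infty .
\]
The enhancement by chaotic stirring thus lies between the linear enhancement by percolating flows \cite{CKOR,KR} and the $A^{1/4}$ enhancement by steady cellular flows \cite{NR,Z}.

\end{document}
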